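\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\newtheorem{theorem}{Theorem}
\newtheorem{propos}{Proposition}[section]
\newtheorem{lemma}[propos]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[propos]{Remark}
\numberwithin{equation}{section}

\title[Algebraic normal form for real hypersurfaces]{Algebraic normal form for real hypersurfaces at generic Levi degeneracy and at finite type points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a complete convergent normal form for real hypersurfaces in $\C^{n+1}$ at generic Levi degeneracy, whose normalizing transformation is algebraic whenever the hypersurface is real-algebraic. The normal form of Kossovskiy and Zaitsev does not have this property. We then obtain a normal form with this property for every holomorphically nondegenerate hypersurface of finite type. Neither hypothesis can be omitted.
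\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

What a normal form tells us depends on the regularity of the coordinate change that produces it. A formal normal form separates formal equivalence classes. A convergent one also describes the moduli space of analytic objects. To describe the moduli space of \emph{algebraic} objects, the normalization must stay within the algebraic category.

For real hypersurfaces, Chern and Moser \cite{CM} found a convergent normal form at Levi-nondegenerate points. Formal normal forms at degenerate points are due to Ebenfelt \cite{Eb} and Kol\'a\v r \cite{Ko}, among others. Kossovskiy and Zaitsev \cite{KZ} obtained a convergent one at points of \emph{generic Levi degeneracy}, where the Levi form has corank one and its determinant has nonzero differential along the Levi kernel. In \cite{KZ2} they treated finite type hypersurfaces in $\C^2$ containing a transverse curve of constant type. For later convergence theorems see \cite{FMT,LS,OSV}. All these convergence proofs integrate differential equations or estimate the formal solution, and give no control of algebraicity.

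Biholomorphisms between holomorphically nondegenerate real-algebraic hypersurfaces are algebraic \cite{We,BR}, while most real-analytic hypersurfaces are not equivalent to algebraic ones \cite{Fo}. Examples and obstructions are given in \cite{HJY,GM,GK}. The normal form of \cite{KZ} does not respect this distinction. Write $z=(x,y)\in\C^{n-1}\times\C$, $w=u+iv$, and $\langle x,\xi\rangle=\sum\varepsilon_jx_j\xi_j$ with $\varepsilon_j=\pm1$. The substitution $W=e^{iw}$ turns the polynomial equation $|W|^2(1+2\langle x,\bar x\rangle)=1-4\re(y^2\bar y)$ into
$$v=\tfrac12\log(1+2\langle x,\bar x\rangle)-\tfrac12\log(1-4\re(y^2\bar y)).$$
This series has real coefficients, no terms mixing $x$ with $y$, and its terms in $y,\bar y$ have degrees divisible by $3$. It is therefore in the normal form of \cite[Theorems 1 and 2]{KZ}, and it is transcendental.

\medskip
In this paper we construct a normal form that is not only convergent but preserves algebraicity. We know of no earlier one with this property. In place of differential equations along a chain, we impose linear conditions along curves that join the Segre variety of the origin to the $w$-axis, and on which $w$ is a multiple of $s^k$. Sorting the powers of $s$ modulo $k$ then yields equations for the axis that contain no derivatives. The idea of transporting jets along Segre varieties comes from \cite{We,BER96}. That the Chern--Moser conditions admit many alternatives was shown in \cite{Za}.

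We turn to the statements. Let $\chi=(\xi,\eta)$ stand for $\bar z$; for $n=1$ the variables $x,\xi$ are absent. As in \cite{KZ}, give $x,y,w$ the weights $3,2,6$, put
$$P=\langle x,\xi\rangle+y^2\eta+y\eta^2,$$
and let $G$ be the group of linear automorphisms $(Cx,\lambda y,\lambda^3w)$, $\lambda\in\R\setminus\{0\}$, of the model $v=P$. Let $\mathcal N$ be the linear space of real power series $\Phi(z,\chi,u)$, with all terms of weight $\ge7$, satisfying the following two sets of conditions.

\smallskip\noindent
(I) The part of $\Phi$ of degree at most one in $\chi$ has the form
$$\eta\,\phi(x,u)+2y^2\eta\,e(z)+u^2y^2\langle r(z),\xi\rangle+2u^2y^3\eta\,q(z,u).$$
Here $\phi=O(|x|^2)$, the series $e,r,q$ are affine in $x$, $q$ is affine in $u$, and $e$ has degree $\le6$ in $y$. The coefficients of the powers $s^{3k+1}$ in $\langle r_x(-2is)x,\xi\rangle$ are Hermitian forms.

\smallskip\noindent
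(II) Along the curve
$$Y:\qquad x=\xi=0,\quad y=-2is,\quad\eta=is,\quad u=2s^3,$$
the following hold, with real parts taken coefficientwise in $s$:
\begin{enumerate}
\item[(a)] $\Phi=0$ and $\Phi_x=0$;
\item[(b)] $\re\Phi_\eta$ contains only powers $s^{3k}$, and $\Phi_{x\eta}$ contains no powers $s^{3k+2}$;
\item[(c)] $\Phi_u,\Phi_{ux}$ have degree $\le9$ in $s$, and $\Phi_\xi,\Phi_{x\xi}$ have degree $\le7$;
\item[(d)] the coefficients of $s^3$ and $s^6$ in $\Phi_{x\xi}$ are Hermitian.
\end{enumerate}

\begin{theorem}\label{T1}
Let $M\subset\C^{n+1}$, $n\ge1$, be a real-analytic hypersurface with generic Levi degeneracy at $p$. There is a local biholomorphism $F$ taking $(M,p)$ to a germ at $0$ of the form
$$v=P(z,\bar z)+\Phi(z,\bar z,u),\qquad\Phi\in\mathcal N.$$
It is unique up to composition with an element of $G$, and so is determined by $dF|_{T^\C_pM}$. If $M$ is real-algebraic, then $F$ and $\Phi$ are algebraic.
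\end{theorem}

Thus the biholomorphism classes of real-algebraic germs with model $v=P$ correspond bijectively to the $G$-orbits of algebraic series in $\mathcal N$. For example, $|y|^4|y+2\bar y|^4\psi(z,\bar z,u)$ lies in $\mathcal N$ for every real-analytic $\psi$. The corresponding germ is equivalent to an algebraic one exactly when $\psi$ is algebraic. Unlike the normal form of \cite{KZ}, ours does not straighten degenerate chains. No algebraic normalization can do so (Remark~\ref{chains}).

The second theorem covers the general case. As in \cite{KZ2}, its conditions are placed on the complex defining function $\Theta$, where $M=\{\bar w=\Theta(\bar z,z,w)\}$. The integer invariant $\nu(M)$ is defined in Section 2; it vanishes for essentially finite hypersurfaces.

\begin{theorem}\label{T2}
Let $M_0\subset\C^{n+1}$ be a holomorphically nondegenerate real-analytic hypersurface of finite type at $0$. In suitable coordinates there are integers $m\le\ell$ and a real affine space $\mathcal N_0$ of power series with the following property. For every real-analytic germ $M$ with the same $\ell$-jet as $M_0$ and with $\nu(M)=\nu(M_0)$, there is exactly one formal map $F=\id+O(m)$ such that the complex defining function of $F(M)$ lies in $\mathcal N_0$. This map converges. It is algebraic if $M$ is real-algebraic.
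\end{theorem}

Any germ formally equivalent to $M_0$ can be moved by a polynomial map to one with the same normal form as $M_0$. Hence $M_0$ is equivalent to an algebraic germ if and only if its normal form is algebraic, and every formal equivalence from $M_0$ onto a real-analytic germ converges. The last assertion fails in infinite type \cite{KS}. A holomorphically degenerate germ has automorphisms tangent to the identity to any order, so uniqueness fails for it. Neither hypothesis can therefore be omitted. The space $\mathcal N_0$ is less explicit than $\mathcal N$, and we leave the case of higher codimension open.

\section{Notations and preliminaries}

Put $Z=(z,w)$, and let $\zeta=(\chi,\tau)$ stand for $\bar Z$. The series $\bar F$ has the conjugate coefficients of $F$, and $O(m)$ denotes terms of order $\ge m$.

We treat convergence and algebraicity together. Fix one of the two classes, convergent series or algebraic series, and call its members \emph{admissible}. Either class is closed under ring operations, conjugation, differentiation, composition, the implicit function theorem, and division when the quotient is a power series.

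Let $M$ be given by $\rho(Z,\zeta):=\tau-\Theta(\chi,Z)=0$, with $T_0M=\{v=0\}$. Write $\Theta_\alpha=\partial^\alpha_\chi\Theta(0,Z)$. The coordinates are \emph{normal} if $\Theta(0,Z)=w$. In normal coordinates, finite type means that $\Theta(\chi,z,0)\not\equiv0$, and holomorphic nondegeneracy means that the matrix $(\partial_z\Theta_\alpha)_\alpha$ has a nonzero $n\times n$ minor \cite[Ch.~11]{BER}. We let $\nu(M)$ be the largest $\nu$ such that $w^\nu$ divides all these minors.

For an invertible formal map $K$ whose differential preserves $\{w=0\}$, let $\tau=\Theta^K(\chi,Z)$ solve $\rho(Z,\bar K(\chi,\tau))=0$. If $H$ maps $M^*$ to $M$, then $\Theta^*(\chi,Z)=\Theta^H(\chi,H(Z))$. More generally, for an ideal $\mathfrak a$,
\begin{equation}\label{compare}
(\bar H-\bar K)(\chi,\Theta^*)\equiv0\bmod\mathfrak a\quad\Longrightarrow\quad\Theta^*(\chi,Z)\equiv\Theta^K(\chi,H(Z))\bmod\mathfrak a,
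\end{equation}
since $\rho(Z,\bar K(\chi,\tau))$ is a unit multiple of $\tau-\Theta^K$. Differentiating $\rho(H,\bar H(\chi,\Theta^*))=0$ in $Z$ shows that each $d\Theta^*_\alpha$ lies in the module generated by the $H^*d\Theta_\beta$. A map between normal coordinates preserves $\{w=0\}$, so $\nu$ is a formal invariant.

Let $\gamma(u)$ be a real curve in $M$ through $0$, transverse to $T^\C_0M$, with $z$-component $a(u)$. Let $t(Z)$ solve $\rho(Z,\bar\gamma(t))=0$, and let $H_\gamma$ be the inverse of $Z\mapsto(z-a(t),t)$. It is admissible if $M$ and $\gamma$ are, and $M_\gamma=H_\gamma^{-1}(M)$ is in normal coordinates. A map $H$ with $H(0,u)=\gamma(u)$ pulls $M$ back to normal coordinates if and only if
\begin{equation}\label{axis}
\rho(H(Z),\bar\gamma(w))=0,\quad\text{that is,}\quad H=H_\gamma\circ(f,w),\quad f(0,w)=0.
\end{equation}

Suppose that $w$ is a fixed real multiple of $s^k$. Every series in $s$ is uniquely of the form $\sum_{j<k}s^jU_j(w)$. We call the $U_j$ its \emph{components}, and their real and imaginary parts its \emph{real components}. Sorting powers of $s$ turns an admissible equation $\mathcal E(s,U(s),p(w))=0$ into a system of admissible equations in $w$, $p$ and the components of $U$. Such systems are solved by the following classical lemma \cite{To}.

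\begin{lemma}\label{hensel}
Let $\mathcal E(w,X)=0$ be a square admissible system.
\begin{enumerate}
\item[(i)] Suppose $\det\mathcal E_X(w,0)$ has order $d$ and $\mathcal E(w,0)=O(j)$ with $j>2d$. Then there is exactly one formal solution $X(w)$ of order $>d$. It is admissible and has order $\ge j-d$.
\item[(ii)] A formal solution along which $\det\mathcal E_X\not\equiv0$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), substitute $X=w^dX'$, multiply by $w^{-d}\mathcal E_X(w,0)^{-1}$, and apply the implicit function theorem. For (ii), apply (i) after subtracting a long Taylor polynomial of the solution.
\end{proof}

\section{The case of generic Levi degeneracy}

We use two elementary facts from \cite[\S\S3.1, 4.1]{KZ}. A polynomial map brings $(M,p)$ to the form $v=P+\Phi$, with $\Phi$ of weight $\ge7$. Every formal equivalence between two such germs is an element of $G$ composed with a map $\id+X$, where $X$ is a vector field of positive weight. Derivatives in $x$ and $\xi$ are identified with vectors by means of $\langle\cdot,\cdot\rangle$, and $^*$ on matrices is the adjoint for this form.

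\subsection{Formal normalization}

Let $X=(f,h,g)$ be homogeneous of weight $j-6>0$. Pulling back by $\id+X$ leaves the terms of weight $<j$ unchanged and adds to $\Phi$, in weight $j$, the series
$$LX=\langle f,\xi\rangle+\langle x,\bar f\rangle+P_yh+P_\eta\bar h-\tfrac1{2i}(g-\bar g),\qquad w=u+iP,\quad\tau=u-iP.$$

\begin{propos}\label{formal}
For every real $\Phi$ homogeneous of weight $j\ge7$ there is exactly one $X$ of weight $j-6$ with $\Phi+LX\in\mathcal N$.
\end{propos}

\begin{proof}
Put $(a,b,c)=X(0,w)$ and $\sigma=\langle x,\bar a'\rangle+y^2\bar b'$. By choosing $g$ we achieve $\Phi(z,0,u)=0$. This condition is preserved exactly when $c$ is real and $g=c+2i(\langle x,\bar a\rangle+y^2\bar b)$. The part of $LX$ linear in $\chi$ is then
\begin{multline}\label{linear}
\langle f-a-(c'+2i\sigma)x,\xi\rangle+\eta\bigl(2y(h+\bar b)-(c'+2i\sigma)y^2\bigr)\\
+\langle x,\bar f_\chi(0,u)\chi\rangle+y^2\,\bar h_\chi(0,u)\chi .
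\end{multline}
We remove the terms $y\eta$ by $\re b$, the Hermitian terms $x\xi$, $y\xi$, $x\eta$ by $f_z(0,u)$, and the terms $xy\eta$, $y^2\eta$ by $h_z(0,u)$. The higher order terms of $f$ and $h$ remove the other terms of type $\xi$ or $y\eta$ times a series in $(z,u)$. So we may assume (I). This already settles $j=7$, since (I) allows no terms of that weight.

By \eqref{linear}, $LX$ satisfies (I) exactly when $b=i\beta$ with $\beta$ real, and
\begin{equation}\label{kernel}
\begin{aligned}
f&=a+(\tfrac12c'+A+2i\sigma)x+w^2y^2r,\\
h&=b+(\tfrac13c'+i\sigma)y+ye+w^2y^2q .
\end{aligned}
\end{equation}
Here $A(w)=-A^*(w)$, the series $a,\beta,c,c',A$ vanish at $0$, and $e,r,q$ are as in (I). No such $X$ has weight $1$. We show that (II) fixes these parameters uniquely.

Along $Y$ we have $w=4s^3$, $\tau=0$, and
$$P_x=P_\xi=P_\eta=0,\quad P_y=3s^2,\quad P_{y\eta}=-2is,\quad P_{\eta\eta}=-4is.$$
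Consequently, along $Y$,
\begin{equation}\label{onY}
\begin{aligned}
LX&=3s^2h-4s^2b+\tfrac i2c,&(LX)_\eta&=-2is\,h-4is\,\bar h(0,is,0),\\
(LX)_x&=3s^2h_x-\bar a,&(LX)_{x\eta}&=-2is\,h_x,\\
(LX)_u&=3s^2h_w+\cdots,&(LX)_{ux}&=3s^2h_{wx}+\cdots,\\
(LX)_\xi&=f,&(LX)_{x\xi}&=f_x+\cdots.
\end{aligned}
\end{equation}
The dots in the third line depend only on $a,\beta,c$. Those in the last line do not depend on $A$ or $r$. The system is triangular, and we solve it in three blocks.

\emph{First block: $\beta$, $c$, and $e,q$ at $x=0$.} Along $Y$, the term $ye$ supplies the powers $s^2,\dots,s^7$ of $h$, and $w^2y^2q$ supplies all higher powers. From $s^{11}$ on, $q$ has two coefficients for each power, and these determine $h$ and $h_w$ independently. So for given $\beta,c$, the conditions on $\Phi$ and $\Phi_u$ determine $e,q$ at $x=0$ uniquely. Now vary $\beta,c$ while keeping $LX=0$ on $Y$. Then $h=\frac43b-\frac{i}{6s^2}c$, and
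\begin{equation}\label{bc}
(LX)_\eta=\tfrac83s\beta-\tfrac1{3s}c-4is\,\bar h(0,is,0).
\end{equation}
The last term vanishes unless $h$ has order $\le7$ along $Y$. This leaves four cases. For $\beta=w,\ w^2$ and $c=w^2,\ w^3$, formula \eqref{kernel} gives respectively
$$h(0,-2is,0)=\tfrac13b,\quad-\tfrac{11}3b,\quad\tfrac i{6s^2}c,\quad\tfrac i{3s^2}c,$$
and then
$$(LX)_\eta=\tfrac52s\beta,\quad\tfrac{139}{48}s\beta,\quad-\tfrac3{8s}c,\quad-\tfrac{11}{32s}c.$$
In all cases, then, $\beta=w^k$ ($k\ge1$) adds a nonzero real multiple of $s^{3k+1}$ to $\Phi_\eta$, and $c=w^k$ ($k\ge2$) adds a nonzero real multiple of $s^{3k-1}$. So the first condition in (b) determines $\beta$ and $c$.

\emph{Second block: $a,e_x,q_x$.} In the same way, the conditions on $\Phi_x$ and $\Phi_{ux}$ determine $e_x,q_x$ for given $a$. If $(LX)_x=0$, then $(LX)_{x\eta}=-\frac{2i}{3s}\bar a(4s^3)$. So the second condition in (b) determines $a$.

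\emph{Third block: $r,A$.} The term $w^2y^2r$ supplies the powers $\ge8$ of $f$ and $f_x$ along $Y$, except that the coefficients of $s^{3k}$ which it gives to $f_x$ must be Hermitian. The series $A$ supplies the skew-Hermitian parts of the coefficients of $s^{3k}$, $k\ge1$. So (d) and the conditions on $\Phi_\xi,\Phi_{x\xi}$ in (c) determine $r$ and $A$.
\end{proof}

By induction on the weight, there is exactly one formal map $H=\id+X$, with $X$ of positive weight, that takes a hypersurface $M^*$ in normal form to $M$. The group $G$ acts on $Y$ by $s\mapsto\lambda s$ and preserves (I) and (II). This proves the formal version of Theorem~\ref{T1}, including uniqueness.

\subsection{Convergence and algebraicity of the normalizing transformation}

Let $M$ be admissible. We show that $H$ is admissible. From now on $\Phi$ refers to $M^*$. For a map $K$ put $E^K=(\Theta^K,\frac i2\Theta^K_\chi)(0,\cdot)$. By (I),
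\begin{equation}\label{segre}
E^H\circ H=\bigl(w,\ x+w^2y^2r,\ \phi(x,w)+y^2(1+2e+2w^2yq)\bigr).
\end{equation}

\begin{lemma}\label{fold}
Let $\mathfrak a=(w^2)$ or $\mathfrak a=0$. Let $E,R,R_n$ be admissible, with $R(0)=0$ and $R_n(0)\ne0$. Suppose that a formal invertible map $H$ and a formal series $\phi$ satisfy
$$E\circ H\equiv\bigl(w,\ x+y^2R,\ \phi(x,w)+y^2R_n\bigr)\bmod\mathfrak a.$$
Then $H$ is congruent modulo $\mathfrak a$ to an admissible map.
\end{lemma}

\begin{proof}
The first $n$ components of $E$ form a submersion, and the last has a nondegenerate critical point on its zero fibre. By the Morse lemma with parameters, there are admissible coordinates in which $E=(w',x',y'^2+\phi_1(x',w'))$. In these coordinates $H$ has components $w'\equiv w$, $x'\equiv x+y^2R$, and $y'$ with
$$y'^2\equiv(\phi-\phi_1)(x,w)+y^2R_1,$$
where $R_1$ is an admissible unit. Differentiation gives $y'y'_y\equiv0$ at $y=0$. Since $H$ is invertible, $y'_y$ is a unit. Hence $y'\equiv0$ at $y=0$, so $\phi\equiv\phi_1$ and $y'\equiv\pm y\sqrt{R_1}$.
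\end{proof}

\step{The map along the Segre variety of the origin.}
Let $K_0$ be the Taylor polynomial of $H$ of degree $2$. By \eqref{compare} with $\mathfrak a=(\chi,w)^3$, the map $E^{K_0}\circ H$ is congruent to \eqref{segre} modulo $w^2$. Since $e$ is a polynomial, Lemma~\ref{fold} gives an admissible map $K\equiv H\bmod w^2$.

\step{The axis.}
Put $Z(s)=(0,-2is,4s^3)$, $\chi(s)=(0,is)$, and
$$\gamma(u)=H(0,u),\qquad U(s)=H(Z(s)),\qquad V(s)=H_x(Z(s)).$$
We claim that these series are admissible. By (I), $\gamma$ lies in the Levi degeneracy set of $M$. This set is an admissible graph over $(x,\im y,u)$, so $\gamma$ is described by $2n$ real series. From \eqref{axis},
\begin{equation}\label{incidence}
\rho(U,\bar\gamma(4s^3))=0,\qquad\rho_Z(U,\bar\gamma(4s^3))\,V=0.
\end{equation}

Write $\Theta^*=w-2i(P+\Psi)$, so that $\Psi=\Phi(z,\chi,w-iP-i\Psi)$. Put $\mu=1+i\Phi_u$. Along $Y$, condition (a) and the chain rule give $\Theta^*=\Theta^*_x=0$ and
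\begin{equation}\label{chain}
\begin{gathered}
\Phi_\chi=\mu\Psi_\chi,\qquad\Phi_{x\chi}=\mu\Psi_{x\chi}+i\Phi_{ux}\Psi_\chi+i\Phi_uP_{x\chi},\\
\Psi_w=\Phi_u/\mu,\qquad\Psi_{wx}=\Phi_{ux}/\mu^2 .
\end{gathered}
\end{equation}
By \eqref{compare}, $\Theta^*-\Theta^K(\chi,H)$ is divisible by $(\Theta^*)^2$. Hence $\Psi$, $\Psi_x$ and the derivatives of $\Psi$ in \eqref{chain} can be computed along $Y$ from $\Theta^K(\chi,H)$. In particular $\Psi,\Psi_x,\Psi_\chi,\Psi_{x\chi}$ are admissible functions of $s,U,V$.

Regard the four polynomials in (c) as given. Consider the system consisting of \eqref{incidence}, the equations $\Psi=\Psi_x=0$, the equations prescribing $\Phi_\xi$ and $\Phi_{x\xi}$, and (b). It is an admissible system for $\gamma$ and the real components of $U,V$, and it contains no derivatives of the unknowns. It is square. Indeed, $U,V$ have $n(n+1)$ entries, matched by the $n+n+(n-1)+(n-1)^2$ equations other than (b), and (b) consists of $2n$ real equations.

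We check that its Jacobian determinant does not vanish identically along our solution. Conjugate all data by the dilation $(\epsilon^3x,\epsilon^2y,\epsilon^6w)$. This only rescales $w$, the unknowns and the equations. As $\epsilon\to0$, each coefficient of the determinant tends to that for the model with $H=K=\id$. So it suffices to treat the model. Denote the variations of $U,V,\gamma$ by $(f,h,g)$, $(f_x,h_x,g_x)$, $(a,i\beta,c)$. The linearized equations other than (b) read
$$g=c-8s^2\beta,\quad g_x=2i\bar a,\quad 6is^2h=g,\quad 6is^2h_x=g_x,\quad f=0,\quad f_x=0.$$
The variations of $\Phi_\eta$ and $\Phi_{x\eta}$ are then $\frac83s\beta-\frac1{3s}c$ and $-\frac{2i}{3s}\bar a$. So (b) forces $\beta=c=a=0$, and the linearization is injective. The claim follows from Lemma~\ref{hensel}(ii).

\step{The frame along the axis.}
Replace $M$ by $M_\gamma$, and $H,K$ accordingly. Then $H$ preserves $w$ and the axis. Let $B(w)$ be the derivative in $z$ of its $z$-component on the axis, with columns $b_1,\dots,b_n$. The row vectors $\vartheta=\frac i2\Theta_\chi(0,Z)$ of $M$ and $M^*$ satisfy
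\begin{equation}\label{frame}
\vartheta^*=(\vartheta\circ H)\,\bar B(w).
\end{equation}
The terms linear in $z$ show that the Levi form of $M$ equals $\langle x,\bar x\rangle$ in the frame $B$. Let $k(u)$ be an admissible vector spanning its kernel, so that $b_n=\lambda(u)k$. The function $z\mapsto\vartheta(z,u)\bar k$ is critical at $0$; let $Q$ be its Hessian. The quadratic terms of \eqref{frame} give $\bar\lambda\,Q(b_j,b_n)=2\delta_{jn}$.

Thus $\lambda^2\bar\lambda=2/Q(k,k)$, so $\lambda$ is admissible. Moreover $b_1,\dots,b_{n-1}$ form an orthonormal basis, for the Levi form, of the $Q$-orthogonal complement of $k$. The Gram--Schmidt process provides an admissible basis of this kind. After an admissible change of coordinates linear in $z$, we may therefore assume that $B=\operatorname{diag}(C,1)$ with $C^*C=1$.

Differentiate the first $n-1$ entries of \eqref{frame} in $x$ at $Z(s)$. We get $1+w^2y^2r_x=C^*(w)T(s)$, where $T$ is admissible because $U,V$ are. Let $T_0(w)$ be the part of $T$ in powers $s^{3k}$. By (I), $S=C^*T_0$ is self-adjoint, and $S(0)=1$. Hence $S=(T_0^*T_0)^{1/2}$, and $C=T_0S^{-1}$ is admissible.

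\step{The whole map.}
The map $K_1=(B(w)z,w)$ is admissible. By \eqref{compare} with $\mathfrak a=(\chi)^2$, we may replace $E^H$ in \eqref{segre} by $E=E^{K_1}$. Evaluate \eqref{segre} and its $x$-derivative at $Z(s)$. Since $\phi=O(|x|^2)$, we find that $r$ is admissible, and so are $q$ and $q_x$ along $Z(s)$.

Let $E'$ be $E$ with its last component replaced by $\Theta^K(\chi(s),\cdot)$. At $Z(s)$ the Jacobian determinant of $E'\circ H$ is a unit multiple of $\Theta^*_y=-6is^2+\cdots$. Its derivatives $\partial_w$ and $\partial_w\partial_x$ there are admissible, by \eqref{chain} and (c). By Cramer's rule, $H_w$ and then $H_{wx}$ are admissible along $Z(s)$. By \eqref{segre}, so are $q_w$ and $q_{wx}$. As $q$ is affine in $x$ and in $w$, it is admissible. Lemma~\ref{fold} with $\mathfrak a=0$ now shows that $H$ is admissible. This proves Theorem~\ref{T1}.\qed

\begin{rema}\label{chains}
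Degenerate chains of algebraic hypersurfaces can be transcendental. Let $X=\re z$ and $M=\{|W|^2=1-2X^3-6X^5\}\subset\C^2$. With $W=e^{iw}$ we have $v=X^3+3X^5+O(X^6)$. Give $z,w$ the weights $1,3$. In the coordinate $z^*=z-iw$, the hypersurface agrees up to weight $5$ with the model $v=(\re z^*)^3$. The construction of \cite[\S3]{KZ} then gives the chain direction $z^*=0$ at the origin. Since $M$ is invariant under translations in $\im z$ and $\re w$, the chain is the curve $(z,W)=(it,e^{it})$. No algebraic map can straighten it.
\end{rema}

\section{The general case}

\subsection{The normalization conditions}

\mbox{}

\step{The axis and the curves.}
The finitely nondegenerate points of $M_0$ form the complement of a proper real-analytic subset \cite[Ch.~11]{BER}. As in \cite{LM}, choose normal coordinates whose axis $\{z=0,\,v=0\}$ is not contained in that subset. Let $\Theta^0$ be the defining function of $M_0$. At a finitely nondegenerate point $(0,u)$, the function $1$ and the entries of $\Theta^0_\chi(0,\cdot,u)$ are linearly independent. Hence the determinant $D(z^0,\dots,z^n,w)$ with rows $(1,\Theta^0_\chi(0,z^i,w))$ is not identically zero.

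Put $\nu=\nu(M_0)$. For any $\Theta$ write $R=(\Theta_{\alpha_1},\dots,\Theta_{\alpha_n})$, where the $\alpha_j$ are chosen so that
$$B:=\partial_zR^0,\qquad\det B=w^\nu\delta,\qquad\delta(z,0)\not\equiv0.$$
Let $k_0=\max|\alpha_j|$. Choose $\mathbf b\in\C^n$ so that $\delta\not\equiv0$ on the line $\mathfrak l=\C\,(\mathbf b,0)$ and $\Theta^0(\lambda\bar{\mathbf b},z,0)\not\equiv0$. Let $\lambda^p\omega(z)$ be the lowest term in $\lambda$ of the latter series, and let $\omega_d$ be the lowest homogeneous part of $\omega$. Here $p,d\ge1$.

Take generic $\mathbf a_0,\dots,\mathbf a_n\in\C^n$, whose first coordinates $\mathbf a_{i1}$ have distinct nonzero moduli. Take $k=d+pt$ with $t>d$ large, and put $Z_i(s)=(\mathbf a_is,s^k)$. Then
\begin{equation}\label{generic}
\det B(Z_i(s))\not\equiv0,\qquad D(\mathbf a_0s,\dots,\mathbf a_ns,s^k)\not\equiv0.
\end{equation}
Indeed, after division by the highest power of $w$, both series are nonzero at $w=0$ for generic $\mathbf a_i$, and we take $k$ above their orders. Next,
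$$\Theta^0(s^t\lambda\bar{\mathbf b},Z_i(s))=s^k\bigl(1+\omega_d(\mathbf a_i)\lambda^p+O(s)\bigr).$$
So there are convergent curves $\chi_i(s)\in\C\bar{\mathbf b}$ with
\begin{equation}\label{link}
\Theta^0(\chi_i,Z_i)=0,\qquad\Theta^0_z(\chi_i,Z_i)\,\mathbf a_i=-d\,s^{k-1}+\cdots\not\equiv0.
\end{equation}
For fixed small $s\ne0$, the span of all vectors $\partial_\chi^\alpha\Theta^0_Z(\chi,Z_i(s))$ does not depend on $\chi$. By \eqref{generic} it is $\C^{n+1}$. Fix $k_1\ge1$ such that the vectors $\partial_\chi^\alpha\Theta^0_Z(\chi_i,Z_i)$, $|\alpha|\le k_1$, have generic rank $n+1$ for each $i$.

\step{Selection of components.}
Put $w=s^k$. Consider unknowns $V_i(s)\in\C[[s]]^{n+1}$, $a\in\C[[w]]^n$ and $c\in\R[[w]]$, and the expressions
\begin{equation}\label{lin}
c-\Theta^0_\chi(0,Z_i)\bar a-V_i^{n+1},\qquad\partial^\alpha_\chi\Theta^0_Z(\chi_i,Z_i)V_i\quad(|\alpha|\le k_1).
\end{equation}
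In real components, these form a matrix over $\R[[w]]$. It is injective: the second group forces $V_i=0$, and then \eqref{generic} forces $a=c=0$. By \eqref{link}, the rows of the first group and the rows with $\alpha=0$ are together independent. Complete them to a nonsingular square matrix by a set $\mathcal S$ of rows with $\alpha\ne0$.

Likewise, the $\C[[w]]$-linear map $a\mapsto(\Theta^0_\chi(0,Z_i)a)_i$ is injective. Choose a set $\mathcal S'$ of $n$ of its components that form a nonsingular matrix.

\step{Division.}
Let $\mathcal O\subset\hO$ be the rings of convergent and formal series in $Z$. Given linear coordinates $\theta_1,\dots,\theta_{n+1}$ with positive integer weights $\lambda_j$, put $\|f\|_\epsilon=\sum|f_\alpha|\epsilon^{\lambda\cdot\alpha}$. Call a linear operator $T$ \emph{tame} if, for some $\kappa$, it lowers the weighted order by at most $\kappa$ and $\|Tf\|_\epsilon\le\epsilon^{-\kappa}\|f\|_\epsilon$ for all small $\epsilon$. Call a space \emph{nested} if it is a finite sum of spaces $\mathbf e\,\C[[\theta_1,\dots,\theta_j]]$, where $j\ge0$ and $\mathbf e$ is a polynomial vector. The next lemma is a version of the decompositions of Rees \cite{Re} and Grauert \cite{Gr}.

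\begin{lemma}\label{division}
Let $A$ be a matrix over $\mathcal O$. For suitable coordinates and weights, the image of $A$ on formal series has a nested complement $\mathcal C_A$ spanned by monomials, and there is a tame $T_A$ with $h-AT_Ah\in\mathcal C_A$ for all $h$. The same coordinates and weights serve for finitely many given matrices, and we may take $\theta_1\not\equiv0$ on $\mathfrak l$.
\end{lemma}

\begin{proof}
We use induction on the number $j$ of variables; the case $j=0$ is linear algebra. Let $\Delta$ be a nonzero minor of maximal size. The projection to its rows is injective on the image of $A$. So we may put the other rows entirely into $\mathcal C_A$, and assume that the image contains all vectors divisible by $\Delta$.

Choose the $\theta_j$-axis generically, so that $\Delta$ has finite order $d$ on it. Weierstrass division by $\Delta$ identifies vectors modulo $\Delta$ with vectors over $\C[[\theta_1,\dots,\theta_{j-1}]]$. The image of $A$ corresponds to the module generated by the remainders of the columns of $\theta_j^iA$, $i<d$. Apply the induction hypothesis to this module.

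The resulting $T_A$ is built from multiplications by fixed convergent series and from these divisions. If $\lambda_i>d\lambda_j$ for $i<j$, then the multiple of $\theta_j^d$ is the only term of least weight in $\Delta$, and the Neumann series shows that division is tame. So we take $\lambda_1\gg\dots\gg\lambda_{n+1}$. Generic choices of the axes give the last assertion.
\end{proof}

Let $z'$ be $n-1$ independent linear forms in $z$ that vanish at $\mathbf b$. Put $\mu=k_1+1+2\nu$ and
$$I=(z)^{k_0+1}\cap\bigcap_iI(Z_i),\qquad J=(z')^{k_1+1}+(w^\mu),$$
where $I(Z_i)$ is the ideal of the curve $Z_i$. Both ideals have polynomial generators. Let the columns of a polynomial matrix $A_J$ generate $J\mathcal O^n$. Apply Lemma~\ref{division} to generators of $BI\mathcal O^n+J\mathcal O^n$ and of $A_J^{-1}(BI\mathcal O^n)$. We obtain complements $\mathcal C_1$ and $\mathcal C_2$. By flatness of completion, the nested space $\mathcal C=\mathcal C_1+A_J\mathcal C_2$ satisfies
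$$\hO^n=BI\hO^n\oplus\mathcal C.$$
Let $Th$ be the unique $X\in I\hO^n$ with $h-BX\in\mathcal C$. Performing the two divisions in turn shows that $T$ is tame, with some constant $\kappa$.

\step{The space $\mathcal N_0$.}
Let $\Theta^\ell$ be the Taylor polynomial of $\Theta^0$ of degree $\ell$, with corresponding $R^\ell$. From now on replace each $\chi_i$ by its Taylor polynomial of degree $\ell$. The space $\mathcal N_0$ consists of the series $\Theta$ such that:
\begin{enumerate}
\item[(A)] $\Theta(0,Z)=w$;
\item[(B)] $\Theta(\chi_i,Z_i)=0$, and the real components of $\partial_\chi^\alpha(\Theta-\Theta^\ell)(\chi_i,Z_i)$ in $\mathcal S$ vanish;
\item[(C)] for $1\le|\beta|\le k_0$, the components of $(\Theta_\beta-\Theta^\ell_\beta)(Z_i)$ in $\mathcal S'$ vanish;
\item[(D)] $R-R^\ell\in\mathcal C$.
\end{enumerate}

\subsection{Construction of the normalizing transformation}

We need two lemmas. The first uses Popescu's nested approximation theorem \cite{Po}, see also \cite[Theorem 1.2]{CPR}. It states the following. Suppose a system of algebraic power series equations has a formal solution in which each unknown depends only on some initial segment $\theta_1,\dots,\theta_j$ of the variables. Then this solution is approximated to any order by algebraic solutions with the same dependence.

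\begin{lemma}\label{implicit}
Let $\mathcal E(Z,X)$ be admissible, and let $\mathcal E(Z,0)$ and $\mathcal E_X(Z,0)-B$ have order $\ge j\ge2\kappa+2$. There is exactly one $X\in I\hO^n$ of weighted order $>\kappa$ with $\mathcal E(Z,X)\in\mathcal C$. It is admissible and has weighted order $\ge j-\kappa$.
\end{lemma}

\begin{proof}
The condition is equivalent to $X=-T(\mathcal E(Z,X)-BX)$. On series of weighted order $>\kappa$, the right side raises the order of differences. This gives existence, uniqueness and the bound on the order. For small $\epsilon$, the right side also maps the ball $\|X\|_\epsilon\le\epsilon^{\kappa+1}$ into itself, with Lipschitz constant $O(\epsilon)$. So $X$ converges.

Suppose $\mathcal E$ is algebraic. Write $X$ as a combination of polynomial generators of $I$, and $\mathcal E(Z,X)$ as an element of the nested space $\mathcal C$. This is an algebraic system with a nested formal solution. Popescu's theorem gives an algebraic solution of weighted order $>\kappa$, which equals $X$ by uniqueness.
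\end{proof}

Let $M$ be admissible and as in Theorem~\ref{T2}. Straightening the curve $M\cap\{z=0\}$ by an admissible map $\id+O(\ell+1)$, we may assume that $M$ is in normal coordinates. The next lemma is the only place where $\nu(M)=\nu$ is used.

\begin{lemma}\label{line}
There is $m_0$, depending only on $M_0$, with the following property. Let $\ell\ge m_0$, let $f,\tilde f=z+O(m_0)$ be formal, and suppose that $R(\tilde f,w)-R(f,w)\in\mathcal C+J\hO^n$. Then $\tilde f-f\in(z',w)^{k_1+1}$.
\end{lemma}

\begin{proof}
The ring $\mathcal A_0=\hO/J$ is free of finite rank over $\C[[\theta_1]]$. So $\mathcal A=\mathcal A_0[\theta_1^{-1}]$ is a finite-dimensional local algebra over $\C((\theta_1))$. Give it the $\theta_1$-adic norm with unit ball $\mathcal A_0$. A series that is nonzero on $\mathfrak l$ is a unit in $\mathcal A$; in particular $I\mathcal A=\mathcal A$.

The space $\mathcal C_1$ maps isomorphically onto $\mathcal A_0^n/BI\mathcal A_0^n$. It therefore consists of a finite-dimensional part and summands $\mathbf e\,\C[[\theta_1]]$, and the latter span a complement $S$ of $B\mathcal A^n$ in $\mathcal A^n$. By tameness, an element of $\mathcal C+J\hO^n=\mathcal C_1+J\hO^n$ of high order has no finite-dimensional part. Thus the projection $\pi\colon\mathcal A^n\to\mathcal A^n/S$ annihilates $R(\tilde f,w)-R(f,w)$.

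Put $B_f=R_z(f,w)$. Since $\nu(M)=\nu$, the determinants of $B$ and $B_f$ are both $w^\nu$ times a series that is nonzero on $\mathfrak l$. Let $N'=\dim\C[z']/(z')^{k_1+1}$. Modulo $(z')^{k_1+1}$, view either matrix as an operator on a free module over the ring of power series in $w$ with coefficients in the fraction field of $\mathfrak l$. Its determinant then has order $\nu N'$, so its cokernel has length $\nu N'$. This cokernel is annihilated by $w^\nu$, so it is also the cokernel on $\mathcal A^n$. Hence $\ker B$ and $\ker B_f$ have the same dimension. Moreover $\ker B_f\subset w^{\mu-\nu}\mathcal A^n$, and $w^{2(\mu-\nu)}=0$.

Fix a complement $E$ of $\ker B$. Then $\pi B|_E$ is bijective. For large $m_0$ so is $\pi B_f|_E$, with a uniformly bounded inverse. So $D:=\tilde f-f=D_1+D_2$, with $D_1\in E$, $D_2\in\ker B_f$ and $|D_j|\le C|D|$. By Taylor's formula, $\pi B_fD_1=-\pi Q(D,D)$, where $Q$ is bilinear with coefficients in $\mathcal A_0$. As $Q(D_2,D_2)=0$, we get $|D_1|\le C'|D|\,|D_1|$. For large $m_0$ this forces $D_1=0$. Then $D\in w^{\mu-\nu}\mathcal A^n$, which proves the lemma.
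\end{proof}

All thresholds in the lemmas, as applied below, depend only on $M_0$. We first take $m$ large, and then $\ell$ large. Call two series \emph{close} if their difference has order at least a number that depends only on $M_0$ and $\ell$ and tends to infinity with $\ell$. We construct $H=F^{-1}$, which maps the normal form $M^*$ to $M$.

\step{Jets along the line.}
Lemma~\ref{implicit} gives an admissible map $K=(f_K,w)$, close to the identity, with $R(f_K,w)-R^\ell\in\mathcal C$.

Suppose that $H=(f_H,g_H)=\id+O(m)$ is formal and that $\Theta^*$ satisfies (A) and (D). By \eqref{compare}, $\Theta^*\equiv\Theta(\chi,H)\bmod(\chi,w)^m$. Hence $g_H\equiv w$ and $R^*\equiv R(f_H,w)$ modulo $w^\mu$. Lemma~\ref{line} shows that $H-K\in(z',w)^{k_1+1}$. Applying \eqref{compare} again, we obtain:
\begin{itemize}
\item[($*$)] for such $H$, the series $\Theta^*$ satisfies (B) if and only if $\Theta^K(\chi,H(Z))$ does.
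\end{itemize}

\step{The axis.}
Write $M$ as $v=\varphi(z,\bar z,u)$. We seek curves $U_i=Z_i+V_i(s)$ and a real curve
$$\gamma=\bigl(a,\ u+c+i\varphi(a,\bar a,u+c)\bigr).$$
We impose $\rho(U_i,\bar\gamma(s^k))=0$, together with (B) for $\Theta^K(\chi,H)$, in which $H(Z_i)$ is replaced by $U_i$. In real components this is a square admissible system. Its value at $V_i=a=c=0$ is close to zero. Its Jacobian there is close to the nonsingular matrix selected from \eqref{lin}. By Lemma~\ref{hensel}(i) it has an admissible solution close to zero. By the first equations, $H_\gamma^{-1}(U_i)=(u_i(s),s^k)$ for some admissible $u_i$.

\step{Jets along the axis.}
We look for $H=H_\gamma\circ(f,w)$ with $f(0,w)=0$ and $f(Z_i)=u_i$. If $\Theta^\gamma$ defines $M_\gamma$, then $\Theta^*=\Theta^\gamma(\bar f(\chi,\Theta^*),f(Z),w)$. Put $v_\beta=\partial^\beta_\chi\bar f(0,w)$. Differentiating at $\chi=0$, we get
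$$\Theta^*_\beta(Z_i)=\Theta^\gamma_\chi(0,u_i,s^k)\,v_\beta(s^k)+\Pi_{\beta,i}.$$
Here $\Pi_{\beta,i}$ is a polynomial in the $\Theta^\gamma_{\beta'}(u_i,s^k)$, and in the $v_{\beta'}$ with $|\beta'|<|\beta|$ and their derivatives. So (C) is a square linear system for $v_\beta$, whose matrix is close to the one selected by $\mathcal S'$. By induction and Cramer's rule, it has unique solutions $v_\beta$, $1\le|\beta|\le k_0$. They are admissible and close to the jets of the identity.

These data are attained by an admissible $f^0$ close to $z$, namely
$$f^0=\sum_\beta\frac{\bar v_\beta(w)z^\beta}{\beta!}+\sum_iz_1^{k_0+1}\psi_i(z_1)\prod_{j\ne i}\bigl(z_1^k-\mathbf a_{j1}^kw\bigr).$$
The condition $f^0(Z_i)=u_i$ determines $\psi_i$ by a division by $s^{k_0+1+nk}$. The formal maps with the same data are exactly the $f=f^0+X$ with $X\in I\hO^n$.

\step{The whole map.}
Let $R^\sharp$ consist of the series $\partial_\chi^{\alpha_j}\Theta^{K_1}(0,\cdot)$, formed for $M_\gamma$ and $K_1=(f^0,w)$. It is admissible and close to $R^0$. By \eqref{compare} with $\mathfrak a=(\chi)^{k_0+1}$, we have $R^*=R^\sharp(f^0+X,w)$ for all $X\in I\hO^n$. Lemma~\ref{implicit} gives an admissible $X$, close to zero, for which (D) holds.

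The map $H=H_\gamma\circ(f^0+X,w)$ is admissible, and it equals $\id+O(m)$ for large $\ell$. It achieves (A) by \eqref{axis}, (C) and (D) by construction, and (B) by ($*$).

Conversely, let $H=\id+O(m)$ be any formal map achieving (A)--(D). By \eqref{axis} and ($*$), the curves $H(0,u)$ and $H(Z_i)$ solve the system for the axis. By Lemma~\ref{hensel}(i) they equal $\gamma$ and $U_i$. Then (C) forces $H=H_\gamma\circ(f^0+X,w)$ with $X\in I\hO^n$, and Lemma~\ref{implicit} determines $X$. This proves Theorem~\ref{T2}.\qed

\end{document}
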